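# Flexibility of hyperbolic lattices and actions of almost hyperbolic manifolds on $\mathbf H^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the restriction of an exotic representation $\mathrm{Isom}(\mathbf H^n)\to\mathrm{Isom}(\mathbf H^\infty)$ to an arbitrary discrete group can be deformed so that the lengths of any finite set of primitive closed geodesics vary independently. We also show that the fundamental group of every closed $n$-manifold with curvature in $[-1-\varepsilon(n),-1]$ is convex-cocompact in $\mathbf H^\infty$. Both results follow from a theorem that corrects almost flat connections in operator norm.

## 1. Introduction

Let $\mathbf H^\infty$ be the separable infinite-dimensional real hyperbolic space, and let $\ell$ denote translation length.

### Previous results

For $n\ge2$ and $0<t<1$, Monod and Py [MP1], following Delzant and Py [DP], constructed irreducible *exotic* representations $\rho_t:\mathrm{Isom}(\mathbf H^n)\to\mathrm{Isom}(\mathbf H^\infty)$ that multiply lengths by $t$. They extended these to self-representations of $\mathrm{Isom}(\mathbf H^\infty)$ in [MP2].

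Xu [X] proved that a representation of a finitely generated group in $\mathrm{Isom}(\mathbf H^\infty)$ is convex-cocompact exactly when its orbit maps are quasi-isometric embeddings, and that this is an open condition. For a closed surface group $\Gamma$, he used bending to deform $\rho_t|_\Gamma$ in a one-parameter family of pairwise non-conjugate representations that are not restrictions of exotic ones.

Duchesne and Simon [DS] built a character variety of actions modulo exotic self-representations. They proved that actions with nonzero length function are determined there by the homothety class of that function. They also gave further examples for groups that split over $\mathbf Z$. Caprace, Loué and Thom [CLT] constructed proper actions on real hyperbolic spaces for automorphism groups of certain buildings.

Apart from varying $t$, the deformations of $\rho_t|_\Gamma$ that I know of need either a splitting of $\Gamma$ or a deformation in some $\mathrm{Isom}(\mathbf H^N)$. A general lattice in dimension $n\ge3$ comes with neither.

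### New results

Let $V$ be the Lorentzian Hilbert space on which $\rho_t$ acts. Write $\mathrm O(V)$ for its orthogonal group and $\mathfrak o(V)$ for the bounded skew-adjoint operators.

**Theorem A.** *Let $n\ge2$ and $0<t<1$, and let $\Gamma<\mathrm{Isom}(\mathbf H^n)$ be any discrete subgroup. There are a ball $\mathcal B$ about $0$ in a real Banach space and representations $\rho^\alpha:\Gamma\to\mathrm O(V)$, $\alpha\in\mathcal B$, with $\rho^0=\rho_t|_\Gamma$. Each $\rho^\alpha(\gamma)$ is real analytic in $\alpha$ for the operator norm, and the following hold.*

1. *Each $\rho^\alpha$ admits an equivariant quasi-isometric embedding $\mathbf H^n\to\mathbf H^\infty$. In particular, $\rho^\alpha$ is convex-cocompact if $\Gamma$ is.*
2. *If $\gamma_1,\dots,\gamma_m$ are loxodromic elements whose axes lie in distinct $\Gamma$-orbits, then $\alpha\mapsto(\ell(\rho^\alpha\gamma_i))_{i\le m}\in\mathbf R^m$ is analytic and is a submersion at $0$.*
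3. *If $\Gamma$ is finitely generated and non-elementary, then for $\alpha$ outside a meagre set, the length function of $\rho^\alpha$ is not proportional to that of any representation in any $\mathrm{Isom}(\mathbf H^N)$ with $N<\infty$.*
4. *If $\Gamma$ is cocompact, every cocycle in $Z^1(\Gamma,\mathfrak o(V))$ is tangent to an analytic path of representations.*

A non-elementary $\Gamma$ has infinitely many orbits of axes. Fix one length and use $m$ others as coordinates. For every $m$, this gives an $m$-parameter family through $\rho_t|_\Gamma$ with pairwise non-proportional length functions. Its members are distinct even in the variety of [DS], and only $\rho^0$ is conjugate to the restriction of an exotic representation. This extends Xu's deformation theorem from one parameter to arbitrarily many, and from surface groups to all non-elementary discrete groups in every dimension.

The second theorem shows that convex-cocompactness in $\mathbf H^\infty$ survives a perturbation of the local geometry, even when the group itself changes.

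**Theorem B.** *Let $n\ge2$ and $0<t_-<t_+<1$. There are $\varepsilon,C>0$ with the following property. For every complete simply connected $n$-manifold $X$ with sectional curvature in $[-1-\varepsilon,-1]$, there are a homomorphism $\mathrm{Isom}(X)\to\mathrm{Isom}(\mathbf H^\infty)$ and an equivariant map $\Phi:X\to\mathbf H^\infty$ such that*
$$t_-\,d(p,q)-C\le d(\Phi p,\Phi q)\le t_+\,d(p,q)+C .$$

**Corollary C.** *There is $\varepsilon(n)>0$ such that, for every complete $n$-manifold $M$ with curvature in $[-1-\varepsilon(n),-1]$, the group $\pi_1M$ has the Haagerup property. If $M$ is closed, $\pi_1M$ has a faithful convex-cocompact representation in $\mathrm{Isom}(\mathbf H^\infty)$.*

*Proof.* By Theorem B, $\pi_1M$ acts metrically properly on $\mathbf H^\infty$, whose distance is conditionally of negative type [FH]. The kernel is finite, hence trivial. If $M$ is closed, the orbit maps are quasi-isometric embeddings, so [X] applies. ∎

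For every $n\ge4$, the corollary covers closed manifolds that are not homotopy equivalent to hyperbolic ones [GT, O]. Some pinching is necessary, since quaternionic hyperbolic lattices have property (T). I do not obtain an explicit value of $\varepsilon(n)$. To my knowledge, all three statements are new.

### Method

An operator on $V$ has a kernel on pairs of boundary points. For each pair we push $\mathbf H^n$ towards the geodesic joining them, which contracts areas. A Sobolev estimate assembles these contractions into an operator-norm contraction of $2$-cocycles. Iterating it turns an almost flat connection into a flat one.

Correcting approximate solutions by cohomological iteration is an idea of Kazhdan [K]; see also [DGLT], and [R] for connections. Gamm and Thom [GaT] use vanishing of second cohomology to integrate Hilbert–Schmidt deformations of regular representations.

Throughout, $n$ and $t$ are fixed, and constants may depend on them. A field of operators is *Borel* if its matrix coefficients are. Integrals of operators are weak integrals.

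## 2. The model

### Hyperbolic space

Put $B(x,y)=x_0y_0-\sum_{i=1}^nx_iy_i$, and let
$$H=\{a:B(a,a)=1,\ a_0>0\},\qquad D=\{x:x_0=1,\ B(x,x)\ge0\},\qquad S=\partial D .$$
Thus $H=\mathbf H^n$, with origin $o=(1,0)$, and $D$ is the closed Klein ball. Write $[v]=v/v_0$. The group $G=\mathrm{Isom}(H)$ acts on $D$ by $g\cdot x=[gx]$. Closed metric balls are written $\mathbb B(a,R)$. For $x\in D$ and $a,b\in H$ we have
$$B(x,a)\le e^{d(a,b)}B(x,b),\qquad |d[a]|_{\rm eucl}\le |da|_{\rm hyp}/B(a,o).\tag{2.1}$$

### The exotic representation

We recall the construction of [MP1]. Put $s=t+(n-1)/2$, and let $\sigma$ be the round probability measure on $S$. By the Funk–Hecke formula, the kernel $B(x,y)^t$ acts on spherical harmonics of degree $j$ by
$$\lambda_j=\lambda_0\prod_{i=0}^{j-1}\frac{i-t}{i+n-1+t}.$$
So $\lambda_0>0$, $\lambda_j<0$ for $j\ge1$, and $|\lambda_j|j^{2s}$ has a positive limit. Therefore
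$$\langle\mu,\mu'\rangle=-\iint B(x,y)^t\,d\mu(x)\,d\mu'(y)$$
extends to a form of signature $(\infty,1)$ on the Sobolev space $V=H^{-s}(S)$. We regard $\mathbf H^\infty$ as its space of negative lines. The Dirac masses $\xi_x$ belong to $V$, and $\rho_t$ is the weighted push-forward
$$\rho_t(g)\xi_x=B(gx,o)^t\,\xi_{g\cdot x}.$$

A vector $e$ with $\langle e,e\rangle=-1$ determines the Hilbert norm $(\langle v,v\rangle+2\langle v,e\rangle^2)^{1/2}$. The identity map between the norms of $e$ and $e'$ has operator norm $\exp d(e,e')$.

Put $e_{go}=\rho_t(g)\lambda_0^{-1/2}\sigma$, and let $\|\cdot\|_a$ be the norm of $e_a$. The norm $\|\cdot\|_o$ is equivalent to the Sobolev norm. Since $-\langle e_{go},e_o\rangle=\int B(gx,o)^t\,d\sigma(x)\asymp e^{t\,d(o,go)}$, we have
$$|d(e_a,e_b)-t\,d(a,b)|\le C.\tag{2.2}$$

### Model spaces and multipliers

A *model space* is an orthogonal sum $E=V\oplus W$. Here $W$ is a separable real Hilbert space, possibly zero, with a unital representation of $C(D,\mathbf R)$ by self-adjoint operators. It carries a Lorentzian form and norms $\|\cdot\|_a$ as above. No constant below depends on $W$.

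We complexify when convenient, extending the form bilinearly and the norms to Hermitian norms. The adjoint for the form is written $A^\dagger$. Note that $\|A\|_a$ is the supremum of $|\langle Av,w\rangle|$ over $\|v\|_a,\|w\|_a\le1$.

Fix integers $k>s+1$ and $l>2k+2n$. A function $f\in C^\infty(D)$ acts on $V$ by multiplication by $f|_S$. It therefore acts on $E$, with $\|\cdot\|_o$-norm at most $C\|f\|_{C^{k-1}}$. Using rotation-invariant $C^k$ norms, put $\|f\|_{k,go}=\|f\circ g\|_{C^k}$. Define $\|F\|_{l,a}$ in the same way for functions on $D\times D$.

For a bounded operator $A$ on $E$, define $(f\otimes h)\star A$ by
$$\langle((f\otimes h)\star A)v,w\rangle=\langle A(fv),hw\rangle .$$
This extends uniquely and continuously to multipliers $F\in C^\infty(D\times D)$, with
$$\|F\star A\|_o\le C\|F\|_{C^l}\|A\|_o.$$
To see this, apply a smooth linear extension operator in each variable, and expand in Fourier series on a torus containing $D\times D$. This gives
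$$F=\sum_i c_i(F)\,f_i\otimes h_i,\qquad \|f_i\|_{C^k},\|h_i\|_{C^k}\le1,\qquad |c_i(F)|\le \bar c_i\|F\|_{C^l},\tag{2.3}$$
where $f_i,h_i,\bar c_i$ are independent of $F$ and $\sum\bar c_i<\infty$. The series also converges in $C^\infty$.

Symmetric multipliers preserve $\mathfrak o(E)$. If $F$ is antisymmetric, then $F\star1\in\mathfrak o(E)$.

For $c>0$, define the *shadow* of $b$ seen from $a$ by
$$\mathrm{Sh}_c(a,b)=\{x\in D:B(x,a)\ge c\,B(x,b)B(a,b)\}.$$
This definition is $G$-equivariant. The next lemma says that exponentially many operators, localised in the shadows of the points of a sphere, have a bounded sum.

**Lemma 2.1.** *Let $\nu$ be a measure on a shell $\{b:j\le d(a,b)<j+1\}$ that gives mass at most $M$ to every unit ball. Let $F_b$ and $A_b$ be Borel families such that $F_b$ is supported in $\mathrm{Sh}_c(a,b)^2$, $\|F_b\|_{l,b}\le1$ and $\|A_b\|_b\le1$. Then*
$$\Big\|\int F_b\star A_b\,d\nu(b)\Big\|_a\le C(c)M,$$
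*where $C(c)$ is independent of $j$.*

*Proof.* After transporting the model by an element of $G$, assume $a=o$. Let $g_b$ be the transvection from $o$ to $b$. We first show that
$$\int\|f_bv\|_b^2\,d\nu(b)\le C(c)M\|v\|_o^2\tag{2.4}$$
whenever $f_b$ is supported in $\mathrm{Sh}_c(o,b)$ and $\|f_b\|_{k,b}\le1$. This is clear for bounded $j$. So let $j$ be large, and put $r=e^{-j}$.

Write $b=(\cosh\tau,\omega\sinh\tau)$ and $x=(1,x')$. Then $B(x,b)\ge\frac12|x'-\omega|^2\sinh\tau$, so $|x'-\omega|\le Cr$ on the shadow. Consequently, the points $b$ of the shell whose shadows contain a given $x$ form a set of bounded diameter, which has measure at most $CM$. This *bounded overlap* gives $\int|f_b|^2d\nu\le CM$ pointwise, and proves (2.4) on $W$.

On $V$, the map $\mu\mapsto(\rho_t(g_b)^{-1}f_b\mu)_b$ is the transpose of
$$\mathcal T:(h_b)_b\longmapsto\int f_b\,B(\cdot,b)^t\,(h_b\circ g_b^{-1})\,d\nu(b).$$
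It suffices to bound $\mathcal T:L^2(\nu;H^s(S))\to H^s(S)$. In the stereographic coordinate $u$ centred at $\omega$,
$$g_b^{-1}(u)=e^\tau u,\qquad B(x,b)=\frac{e^{-\tau}+e^\tau|u|^2}{1+|u|^2},$$
and the shadow lies in $\{|u|\le Cr\}$. So the integrand has the form $r^t(\chi_bh_b)(e^\tau u)$, where $\chi_b$ has uniformly bounded support and uniformly bounded $C^k$ norm. For $i=0$ and $i=k$, its $H^i$ norm is at most
$$Cr^{t+(n-1)/2-i}\|h_b\|_{H^i}=Cr^{s-i}\|h_b\|_{H^i}.$$
Bounded overlap and Cauchy–Schwarz, applied to each derivative, bound $\mathcal T:L^2(\nu;H^i)\to H^i$ by $CM^{1/2}r^{s-i}$. Interpolation to $i=s$ gives the bound $CM^{1/2}$. This proves (2.4).

Now $F_b\circ(g_b\times g_b)$ is supported where $B(x,\zeta),B(y,\zeta)\ge c$, with $\zeta=[g_b^{-1}o]$. Expand it by (2.3) and multiply by $\chi(B(x,\zeta))\chi(B(y,\zeta))$, where the smooth function $\chi$ is $0$ below $c/2$ and $1$ above $c$. We obtain
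$$F_b=C\sum_i\bar c_i\,f_{i,b}\otimes h_{i,b},$$
with factors supported in $\mathrm{Sh}_{c/2}(o,b)$ and of $\|\cdot\|_{k,b}$-norm at most $1$. For each $i$, Cauchy–Schwarz and (2.4) give
$$\int|\langle A_bf_{i,b}v,h_{i,b}w\rangle|\,d\nu\le CM\|v\|_o\|w\|_o .$$
Sum over $i$. ∎

## 3. Contracting 2-cocycles

Let $T\ge1$. For $a\in H$ and $x,y\in D$, put $\hat x=x/B(x,a)$ and $\hat y=y/B(y,a)$, and define
$$v=a+T(\hat x+\hat y),\qquad \varphi^{xy}(a)=v/\sqrt{B(v,v)}\in H.$$
This map is smooth, $G$-equivariant and symmetric in $x,y$. With $\beta=B(\hat x+\hat y,\hat x+\hat y)\ge0$, we have
$$B(a,v)=1+2T,\qquad B(v,v)=1+4T+T^2\beta,\qquad B(\hat x,v)\le1+T\beta .$$
Hence $B(a,v)^2\le(1+T)B(v,v)$ and $B(\hat x,v)B(a,v)\le3B(v,v)$. In other words,
$$\cosh d(a,\varphi^{xy}(a))\le\sqrt{1+T},\qquad x,y\in\mathrm{Sh}_{1/3}(a,\varphi^{xy}(a)).\tag{3.1}$$

Fix a smooth $G$-invariant kernel $\kappa\ge0$ on $H\times H$, supported where $d(a,b)\le1/5$, with $\int\kappa(a,b)\,db=1$. Define real symmetric multipliers
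$$w_a(b)(x,y)=\kappa(\varphi^{xy}(a),b).$$
Below, $dw_a$ is the differential in the variable $a$.

A *cochain* is a locally bounded Borel map $u:H\times H\to\mathfrak o(E)$ with $u(b,a)=-u(a,b)$. Put
$$\delta u(b_0,b_1,b_2)=u(b_0,b_1)+u(b_1,b_2)+u(b_2,b_0).$$
Define a new cochain by
$$\begin{aligned}Qu(a_0,a_1)={}&\int w_{a_0}(b)\star u(a_0,b)\,db+\int w_{a_1}(b)\star u(b,a_1)\,db\\&+\iint\Big(\int_{[a_0,a_1]}w_a(b)\,dw_a(b')\Big)\star u(b,b')\,db\,db' .\end{aligned}\tag{3.2}$$
Put $R_T=\operatorname{arcosh}\sqrt{1+T}+2$. For $a_0,a_1\in\mathbb B(o,1)$, formula (3.2) uses only the values of $u$ on $\mathbb B(o,R_T)^2$.

Since $\int w_a(b)\,db=1$ and $\int dw_a(b)\,db=0$, substitution in (3.2) shows that
$$u(a,b)=h(b)-h(a)\quad\Longrightarrow\quad Qu=u.\tag{3.3}$$

**Proposition 3.1.** *There is a constant $C_*$, independent of $T$, such that for $a_1,a_2\in\mathbb B(o,1)$,*
$$\|\delta Qu(o,a_1,a_2)\|_o\le C_*T^{-1/2}\sup\|\delta u(b_0,b_1,b_2)\|_{b_0}.$$
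*The supremum is over triples in $\mathbb B(o,R_T)$ of diameter at most $1/2$.*

*Proof.* Let $\Delta$ be the geodesic triangle with vertices $o,a_1,a_2$. For $\mathbf b=(b_0,b_1,b_2)$, put
$$\Omega_{\mathbf b}=\kappa(\cdot,b_0)\,d\kappa(\cdot,b_1)\wedge d\kappa(\cdot,b_2),\qquad F_{\mathbf b}(x,y)=\int_\Delta(\varphi^{xy})^*\Omega_{\mathbf b}.$$
The integrals of $F_{\mathbf b}$ over $b_1$ and over $b_2$ both vanish. By Stokes' theorem, its integral over $b_0$ is $\int_{\partial\Delta}w_a(b_1)\,dw_a(b_2)$. The terms in the first line of (3.2) cancel around $\partial\Delta$. Therefore
$$\delta Qu(o,a_1,a_2)=\iiint F_{\mathbf b}\star\delta u(\mathbf b)\,d\mathbf b.\tag{3.4}$$

Put $\lambda=\cosh d(o,b_0)$. By (3.1), $F_{\mathbf b}$ vanishes unless $\mathbf b$ is one of the triples in the statement and $\lambda\le C\sqrt T$. By (3.1) and (2.1), it is supported in $\mathrm{Sh}_c(o,b_0)^2$ for an absolute constant $c>0$. We claim that
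$$\|F_{\mathbf b}\|_{l,b_0}\le C\lambda/T.\tag{3.5}$$

To prove this, move the configuration by an isometry taking $b_0$ to the origin. For $a$ in the moved triangle, put $\zeta=[a]$ and $\theta=B(a,o)^2/T$. Then $B(a,o)\asymp\lambda$, and
$$[\varphi^{xy}(a)]=\Psi^{xy}(\theta,\zeta):=\Big[\theta\zeta+\frac{x}{B(x,\zeta)}+\frac{y}{B(y,\zeta)}\Big].$$
The map $\Psi$ is smooth in all its variables wherever $\theta\ge0$ and $B(x,\zeta),B(y,\zeta)>0$. By (3.1), the integrand defining $F_{\mathbf b}$ is supported in a fixed compact set
$$0\le\theta\le C,\qquad x,y,\zeta\in D,\qquad B(x,\zeta),B(y,\zeta)\ge c .$$
The forms $\Omega_{\mathbf b}$, extended by zero to $D$, have uniformly bounded derivatives of each order. So on this compact set the coefficients of $(\Psi^{xy})^*\Omega_{\mathbf b}$ have uniformly bounded derivatives in $(\theta,\zeta,x,y)$.

At $\theta=0$, the map $\zeta\mapsto\Psi^{xy}(0,\zeta)$ takes values in the segment $[x,y]$, so it has rank at most one. Thus the $d\zeta\wedge d\zeta$ coefficients vanish at $\theta=0$ for all $x,y$. These coefficients, and their $(x,y)$-derivatives up to order $l$, are therefore $O(\theta)$. The $d\theta\wedge d\zeta$ coefficients and their derivatives are $O(1)$.

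Along the triangle, (2.1) gives $|d\zeta|\le C/\lambda$ and $|d\theta|\le2\theta$. So the integrand and its $(x,y)$-derivatives are $O(\theta/\lambda^2+\theta/\lambda)=O(\lambda/T)$. The triangle has area at most $\pi$, which proves (3.5).

In (3.4), write $b_i=g_{b_0}b_i'$ with $b_1',b_2'\in\mathbb B(o,1/2)$. For fixed $b_1',b_2'$, apply Lemma 2.1 to the integral in $b_0$ over each shell. The proposition follows because $\sum_{e^j\le C\sqrt T}e^j/T\le C'T^{-1/2}$. ∎

## 4. Correcting almost flat connections

Let $X$ be a complete simply connected $n$-manifold of nonpositive curvature, and let $\Gamma$ be any group of isometries of $X$. For $z\in X$, carry out the constructions of §2 with $T_zX$ in place of $\mathbf R^n$. This gives $H_z,D_z,S_z,V_z$ and a chart
$$\psi_z=\exp_z\circ\exp_o^{-1}:H_z\to X.$$

A *model bundle* is a family of model spaces $E_z=V_z\oplus W_z$, realised on a common underlying space, whose forms, norms and module structures are Borel in $z$. We require $\Gamma$ to act by maps $\gamma:E_z\to E_{\gamma z}$ that preserve all this structure, compatibly with $d\gamma$. An unadorned norm on $E_z$ means $\|\cdot\|_o$.

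A *connection* is an equivariant Borel family of form-preserving isomorphisms $U(z,p):E_p\to E_z$, defined for $d(z,p)\le1$, with $U(z,z)=1$ and $U(p,z)=U(z,p)^{-1}$. We allow complex connections. Extend $U$ to all pairs by multiplying along $[z,p]$, cut into $\lceil d(z,p)\rceil$ equal pieces. Put
$$\|U-U'\|=\sup_{d(z,p)\le1}\|U(z,p)-U'(z,p)\|,$$
$$\operatorname{def}U=\sup_{\operatorname{diam}\{z,p,q\}\le1}\|U(z,p)U(p,q)U(q,z)-1\|.$$
The connection is *flat* if $\operatorname{def}U=0$.

For $R\ge1$, call $U$ *$(R,\eta)$-admissible* if $\operatorname{def}U\le\eta$ and the following hold for all $z$.

* **(A1)** On $\mathbb B(o,R)$, the chart $\psi_z$ changes lengths of tangent vectors by a factor in $[e^{-\eta},e^\eta]$.
* **(A2)** If $p=\psi_z(b)\in\mathbb B(z,R)$ and $v\in E_p$, then $e^{-\eta}\|v\|\le\|U(z,p)v\|_b\le e^\eta\|v\|$.
* **(A3)** If $d(z,p)\le1$, there is an isometry $g:H_p\to H_z$ such that $g\psi_p^{-1}$ is within $\eta$ of $\psi_z^{-1}$ on $\mathbb B(z,R)$, and
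$$\|U(z,p)\,f\,U(p,z)-f\circ g^{-1}\|\le\eta\|f\|_{C^k}\qquad\text{for all }f\in C^\infty(D_p).$$

For $\eta\le1$, (A2) and (2.2) bound $U(z,p)$ uniformly for $d(z,p)\le1$. Hence a connection within a small distance $\eta'$ of $U$ is $(R,\eta+C_R\eta')$-admissible.

**Theorem 4.1.** *There are $R,\eta_0,C>0$, depending only on $n$ and $t$, such that every $(R,\eta_0)$-admissible connection $U$ determines a flat connection $U^\flat$ with*
$$\|U^\flat-U\|\le C\operatorname{def}U.$$
*If $U$ is real, so is $U^\flat$. Holomorphic families of admissible connections give holomorphic families of flat ones.*

*Proof.* Fix $T$ with $C_*T^{-1/2}\le1/8$, and put $R=R_T+1$. From now on, implied constants may depend on $T$. Suppose that $U$ is $(R,\eta)$-admissible with $\eta$ small, and put $\mathfrak d=\operatorname{def}U\le\eta$. We construct a connection $U'$ with
$$\|U'-U\|\le C\mathfrak d,\qquad\operatorname{def}U'\le\mathfrak d/2.\tag{4.1}$$

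*Step 1: the correction.* Consider a closed path with a bounded number of steps of length at most $1$. By convexity of the distance in $X$, it can be filled by a bounded number of triangles of diameter at most $1$: subdivide it and cone it to a vertex. Its holonomy is therefore $1+O(\mathfrak d)$. So for $p,q\in\mathbb B(z,R)$ we can define
$$u_z(p,q)=\log\big(U(z,p)U(p,q)U(q,z)\big)\in\mathfrak o(E_z).$$
This is antisymmetric in $p,q$ and has size $O(\mathfrak d)$. We regard it as a cochain on a ball of $H_z$ through $\psi_z$. For $d(z,p)\le1$, set
$$\Theta(z,p)=Qu_z(o,\psi_z^{-1}p),\qquad U'(z,p)=e^{\Theta(z,p)/2}\,U(z,p)\,e^{-\Theta(p,z)/2}.$$
Then $U'$ is a connection, and $\|U'-U\|=O(\mathfrak d)$.

*Step 2: change of base point.* Let $p=\psi_z(a)$ and $q=\psi_z(b)$ lie in $\mathbb B(z,1)$, with $d(p,q)\le1$. We claim that
$$U(z,p)\Theta(p,q)U(p,z)=Qu_z(a,b)-u_z(p,q)+O(\eta\mathfrak d).\tag{4.2}$$

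For $p',q'\in\mathbb B(z,R)$, put
$$\tilde u(p',q')=u_z(p,p')+u_z(p',q')-u_z(p,q').$$
Multiplying the three corresponding holonomies gives, for $p',q'\in\mathbb B(p,R_T)$,
$$U(z,p)\,u_p(p',q')\,U(p,z)=\tilde u(p',q')+O(\mathfrak d^2).$$
By (A3) and (2.3), for every multiplier $F$ and every operator $A$ on $E_p$,
$$U(z,p)(F\star A)U(p,z)=\big(F\circ(g\times g)^{-1}\big)\star\big(U(z,p)AU(p,z)\big)+O(\eta\|F\|_{C^l}\|A\|).$$

Apply these two formulas to the integrals (3.2) that define $\Theta(p,q)$, written as integrals over $X$. Compare the result with $Q\tilde u(a,b)$, also written as an integral over $X$. The cochain $\tilde u=O(\mathfrak d)$ is evaluated at the same points in both expressions. There are only two differences.

* The volume elements come from $\psi_p$ and from $\psi_z$. By (A1), their ratio is $1+O(\eta)$.
* By equivariance of $w$, the multipliers are computed in the charts $g\psi_p^{-1}$ and $\psi_z^{-1}$. They depend smoothly on the points of $H_z$, so by (A3) they differ by $O(\eta)$ in $C^l$.

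Thus the left side of (4.2) equals $Q\tilde u(a,b)+O(\eta\mathfrak d)$. Applying (3.3) to $h=u_z(p,\cdot)$ gives $Q\tilde u(a,b)=Qu_z(a,b)-u_z(p,q)$. This proves (4.2).

*Step 3: the new defect.* Use (4.2) for both $(p,q)$ and $(q,p)$. We obtain
$$U(z,p)U'(p,q)U(q,z)=1+Qu_z(a,b)+O(\eta\mathfrak d).$$
Multiplying around the triangle $z,p,q$ gives
$$U'(z,p)U'(p,q)U'(q,z)=1+\delta Qu_z(o,a,b)+O(\eta\mathfrak d).$$
Let $(b_0,b_1,b_2)$ be a triple as in Proposition 3.1. By (A1), the points $p_i=\psi_z(b_i)$ form a triple of diameter at most $1$. Moreover,
$$\delta u_z(b_0,b_1,b_2)=U(z,p_0)\big(U(p_0,p_1)U(p_1,p_2)U(p_2,p_0)-1\big)U(p_0,z)+O(\mathfrak d^2).$$
By (A2), its $\|\cdot\|_{b_0}$-norm is at most $e^{2\eta}\mathfrak d+O(\mathfrak d^2)\le2\mathfrak d$. Proposition 3.1 now gives $\operatorname{def}U'\le\mathfrak d/4+O(\eta\mathfrak d)$. So (4.1) holds whenever $\eta\le\eta_1$, for some $\eta_1=\eta_1(n,t)>0$.

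*Step 4: iteration.* Put $U_0=U$ and $U_{j+1}=U_j'$. As long as (4.1) applies, we have $\operatorname{def}U_j\le2^{-j}\mathfrak d$ and $\|U_j-U\|\le2C\mathfrak d$. If $\eta_0$ is small enough, the second bound keeps every $U_j$ $(R,\eta_1)$-admissible. Hence $U_j$ converges to a flat connection $U^\flat$.

Each step is composed of products, power series and bounded linear maps that preserve reality. The convergence is uniform in $U$. This gives the last two assertions. ∎

**Lemma 4.2.** *Given $0<t_-<t<t_+$, there are $R',C$ such that every real flat $(R',1)$-admissible connection yields a representation $\Gamma\to\mathrm O(E_{z_0})$ and an equivariant map $\Phi:X\to\mathbf H^\infty$ satisfying the inequalities of Theorem B.*

*Proof.* Since $X$ is simply connected, $U(z,p)U(p,q)=U(z,q)$ for all triples. Fix $z_0\in X$. Then $\gamma\mapsto U(z_0,\gamma z_0)\circ\gamma$ is a representation. Let $e^p$ be the vector $e_o$ of $E_p$, and let $\Phi(p)$ be the line of $U(z_0,p)e^p$. This map is equivariant.

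For $p=\psi_z(b)\in\mathbb B(z,R')$, condition (A2) gives $d(U(z,p)e^p,e_b)\le1$. By (2.2),
$$|d(\Phi z,\Phi p)-t\,d(z,p)|\le C_0\qquad\text{when }d(z,p)\le R',$$
with $C_0$ independent of $R'$.

Cut a longer geodesic segment $[p,q]$ into $N$ pieces with lengths in $[R'/4,R'/2]$. Let $y_0,\dots,y_N$ be the images of the division points. The Gromov products $(y_{i-1}|y_{i+1})_{y_i}$ are at most $2C_0$. Let $\delta_0$ be a hyperbolicity constant of $\mathbf H^\infty$, and take $R'$ so large that $d(y_i,y_{i+1})>4C_0+2\delta_0$. The four-point inequality gives $(y_0|y_{i+1})_{y_i}\le2C_0+\delta_0$ by induction. Hence
$$|d(\Phi p,\Phi q)-t\,d(p,q)|\le C_1N\le4C_1d(p,q)/R',$$
with $C_1$ independent of $R'$. Take $R'$ large. ∎

## 5. Proof of Theorem A

Take $X=H$ and $W_z=0$. The charts $\psi_z$ are isometries, and they identify $E_z$ with $(V,\|\cdot\|_z)$. The group $\Gamma$ acts through $\rho_t$. The connection $U\equiv1$ is $(R,0)$-admissible for every $R$.

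Let $\mathcal Z$ be the real Banach space of equivariant Borel maps $\alpha:H\times H\to\mathfrak o(V)$ such that
$$\alpha(a,b)+\alpha(b,b')=\alpha(a,b'),\qquad\|\alpha\|:=\sup_{d(a,b)\le1}\|\alpha(a,b)\|_a<\infty .$$
For small $\alpha$ in the complexification of $\mathcal Z$, the connection $U_\alpha(a,b)=e^{\alpha(a,b)}$ is $(R,C_R\|\alpha\|)$-admissible and has defect $O(\|\alpha\|^2)$. For $\alpha$ in a small real ball $\mathcal B$, put
$$\rho^\alpha(\gamma)=U_\alpha^\flat(o,\gamma o)\,\rho_t(\gamma).$$
By Theorem 4.1, these are representations that depend analytically on $\alpha$, and
$$\rho^\alpha(\gamma)=(1+\alpha(o,\gamma o))\rho_t(\gamma)+O_\gamma(\|\alpha\|^2).\tag{5.1}$$

**Part 1.** Shrink $\mathcal B$ so that Lemma 4.2 applies. Convex-cocompactness then follows from [X].

**Part 2.** Let $\gamma$ be loxodromic, with attracting and repelling points $x_+,x_-\in S$. By Part 1, every $\rho^\alpha(\gamma)$ is loxodromic. So $\exp\ell(\rho^\alpha\gamma)$ is a simple isolated eigenvalue, and $\ell_\gamma(\alpha):=\ell(\rho^\alpha\gamma)$ is analytic on $\mathcal B$. At $\alpha=0$, the corresponding right and left eigenvectors are $\xi_{x_+}$ and $\langle\cdot,\xi_{x_-}\rangle$. By (5.1),
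$$d_0\ell_\gamma(\alpha)=\frac{\langle\alpha(o,\gamma o)\xi_{x_+},\xi_{x_-}\rangle}{\langle\xi_{x_+},\xi_{x_-}\rangle}.\tag{5.2}$$

We construct elements of $\mathcal Z$ as Poincaré series. Let $\chi\in C^\infty(D\times D)$ be real, symmetric and zero near the diagonal. Let $\vartheta$ be a smooth odd function equal to $1/2$ on $[1,\infty)$. Define the antisymmetric multiplier
$$h_a(x,y)=\chi(x,y)\,\vartheta\Big(\log\frac{B(y,a)}{B(x,a)}\Big).$$

Let $d(a,b)\le1$. On the support of $\chi$, the sum $B(x,\zeta)+B(y,\zeta)$ has a positive lower bound for $\zeta\in D$. Where $h_b\ne h_a$, (2.1) shows that $B(y,a)/B(x,a)\in[e^{-3},e^3]$. So $B(x,[a])$ and $B(y,[a])$ are both bounded below there. Thus $h_b-h_a$ is supported in $\mathrm{Sh}_c(a,o)^2$ for some $c=c(\chi)>0$. On this region, $h_a$ is a smooth function of $([a],x,y)$ with bounded derivatives. By (2.1),
$$\|h_b-h_a\|_{l,o}\le C_\chi e^{-d(a,o)}.$$

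Put
$$\alpha_\chi(a,b)=\sum_{\beta\in\Gamma}\Big((h_{\beta^{-1}b}-h_{\beta^{-1}a})\circ(\beta^{-1}\times\beta^{-1})\Big)\star1 .$$
Since $\Gamma$ is discrete, the stabiliser of $o$ is finite, and a unit ball contains a bounded number of points of $\Gamma o$. For $d(a,b)\le1$, Lemma 2.1 shows that any set of terms with $j\le d(a,\beta o)<j+1$ has a sum of $\|\cdot\|_a$-norm $O(e^{-j})$. So the series converges unconditionally in norm, with a bound uniform in $a,b$. Each term is a cocycle, and $\Gamma$ permutes the terms. Hence $\alpha_\chi\in\mathcal Z$.

We have $\langle(F\star1)\xi_x,\xi_y\rangle=F(x,y)\langle\xi_x,\xi_y\rangle$. In (5.2), the terms indexed by a coset $\langle\gamma\rangle\beta$ therefore contribute
$$\sum_{j\in\mathbf Z}\big(h_{\beta^{-1}\gamma^{j+1}o}-h_{\beta^{-1}\gamma^jo}\big)(\beta^{-1}\cdot x_+,\beta^{-1}\cdot x_-).$$
This sum telescopes, and the factor $\vartheta$ tends to $\pm1/2$ as $j\to\pm\infty$. We obtain
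$$d_0\ell_\gamma(\alpha_\chi)=\sum_{\beta\in\langle\gamma\rangle\backslash\Gamma}\chi(\beta^{-1}\cdot x_+,\beta^{-1}\cdot x_-).$$

The translates of an axis form a locally finite family in $H$. So the orbit of its pair of endpoints is closed and discrete in the complement of the diagonal. Choose $\chi_i\ge0$ positive at the endpoint pair of $\gamma_i$, and zero on the orbits of the endpoint pairs of the other $\gamma_j$. The matrix $(d_0\ell_{\gamma_j}(\alpha_{\chi_i}))$ is then diagonal with positive diagonal entries. This proves Part 2.

**Part 3.** Suppose that $\Gamma$ has $r$ generators. Fix $N$, and choose $\gamma_1,\dots,\gamma_m$ as in Part 2 with $m>1+r\dim\mathrm{Isom}(\mathbf H^N)$. Write the $\gamma_i$ as words in the generators. Their translation lengths are smooth functions on the open subset of $\mathrm{Isom}(\mathbf H^N)^r$ where all these words are loxodromic. The positive multiples of the resulting length vectors therefore lie in a countable union of compact null subsets of $\mathbf R^m$.

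By Part 2 and analyticity, $(\ell_{\gamma_i})_i$ is a submersion on a dense open subset of $\mathcal B$. So the preimage of each of these compact sets is closed and nowhere dense. Take the union over these sets and over $N$.

**Part 4.** Let $c\in Z^1(\Gamma,\mathfrak o(V))$. Choose $f\in C_c(H)$ with $\sum_\gamma f(\gamma^{-1}a)=1$, and put $h(a)=\sum_\gamma f(\gamma^{-1}a)c(\gamma)$. Then
$$h(\gamma a)=c(\gamma)+\operatorname{Ad}\rho_t(\gamma)\,h(a).$$
By cocompactness, $\alpha(a,b)=h(b)-h(a)$ belongs to $\mathcal Z$. By (5.1), the path $\tau\mapsto e^{\tau h(o)}\rho^{\tau\alpha}e^{-\tau h(o)}$ has tangent cocycle $c$. ∎

## 6. Proof of Theorem B

We must build an admissible connection on $X$. Applying $\rho_t$ to approximate changes of charts does not work, because $\rho_t$ is not norm continuous. Instead we write $\rho_t$ as a compact perturbation of a unitary representation, and transplant the compact part to $L^2(X)$.

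### The model modulo compact operators

Let $M(f)$ denote multiplication by $f$. Let $\pi$ be the unitary representation of $G$ on $L^2(S,\sigma)$ given by
$$\pi(g)h(x)=B(x,go)^{-(n-1)/2}\,h(g^{-1}\cdot x).$$
On densities we have $\rho_t(g)=\pi(g)M(|g'|^{-s})$, where $|g'|(x)=1/B(gx,o)$ is the conformal factor.

Let $\Lambda:V\to L^2(S)$ multiply harmonics of degree $j$ by $|\lambda_j|^{1/2}$. It commutes with rotations, so we may put
$$\Lambda_{go}=\pi(g)\Lambda\rho_t(g)^{-1}.$$
Then $\Lambda_a$ is an isometry from $(V,\|\cdot\|_a)$ onto $L^2(S)$. Define operators $N(a,b)$, $K_a(f)$ and $J_a$ on $L^2(S)$ by
$$N(a,b)=\Lambda_a\Lambda_b^{-1},\qquad K_a(f)=\Lambda_af\Lambda_a^{-1}-M(f),\qquad\langle v,w\rangle=(J_a\Lambda_av,\Lambda_aw)_{L^2}.$$
Conjugation by $\pi(g)$ sends them to $N(ga,gb)$, $K_{ga}(f\circ g^{-1})$ and $J_{ga}$.

**Lemma 6.1.** *The operators $N(a,b)-1$, $J_a-1$ and $K_a(f)$ are compact. They are norm continuous in $a,b$, uniformly for $\|f\|_{C^k}\le1$. For bounded $a,b$ and $\|f\|_{C^k}\le1$, they form a norm-precompact set.*

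*Proof.* The operator $J_{go}$ is the reflection in the unit vector $\pi(g)1$, which settles its case.

For the others we use the standard pseudodifferential calculus [S]. Let $P=(1+\Delta_S)^{-s/2}$, where $\Delta_S$ is the nonnegative Laplacian. The asymptotics of $\lambda_j$ give $\Lambda=c(1+K)P$, with $K$ compact and $1+K$ invertible.

Since $g$ is conformal, the principal symbol of $\pi(g)^{-1}P\pi(g)$ is $|g'|^s$ times that of $P$. Thus
$$\pi(g)^{-1}P\rho_t(g)P^{-1}=\pi(g)^{-1}P\pi(g)\,M(|g'|^{-s})\,P^{-1}$$
is a continuous family of pseudodifferential operators of order $0$ with principal symbol $1$. It equals $1+K'_g$, with $K'_g$ compact and norm continuous in $g$. Then
$$N(o,go)=(1+K)\,\pi(g)(1+K'_g)(1+K)^{-1}\pi(g)^{-1}.$$
Conjugation by a strongly continuous unitary representation is norm continuous on compact operators. This proves the assertions for $N(a,b)=N(o,a)^{-1}N(o,b)$.

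Finally, $PM(f)P^{-1}-M(f)$ has order $-1$, so $K_o(f)$ is compact. We have $\|K_o(f)\|\le C\|f\|_{C^{k-1}}$, and the unit ball of $C^k$ is precompact in $C^{k-1}$. The case of general $a$ follows by conjugating $\Lambda f\Lambda^{-1}$ by $N(a,o)$. ∎

### The bundle

Let $X$ have curvature in $[-1-\varepsilon,-1]$, and let $\Gamma=\mathrm{Isom}(X)$. Fix a radius $R$ and a large parameter $L$. We write $o(1)$ for a quantity whose supremum, over all such $X$ and all points concerned, tends to zero when first $\varepsilon\to0$ and then $L\to\infty$.

Write the volume of $X$ in polar coordinates at $z$ as $j_z(r,\omega)\,dr\,d\sigma(\omega)$. Define an isometric embedding $I_z:L^2(S_z)\to L^2(X)$ and a map $\beta_z:X\to D_z$ by
$$I_zh(\exp_zr\omega)=\frac{\mathbf 1_{[L,2L]}(r)\,h(\omega)}{\sqrt{L\,j_z(r,\omega)}},\qquad\beta_z(\exp_zr\omega)=\Big(1,\ \min\Big\{1,\frac{\tanh r}{\tanh L}\Big\}\,\omega\Big).$$
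For $f\in C(D_z)$ we have $M(f\circ\beta_z)I_z=I_zM(f)$. So $W_z=(\operatorname{im}I_z)^\perp$ is a $C(D_z)$-module. Identifying $V_z$ with $\operatorname{im}I_z$ through $I_z\Lambda$, we obtain a model bundle
$$E_z=V_z\oplus W_z=L^2(X),$$
on which $\Gamma$ acts by translation of functions.

For $p=\psi_z(a)$ and $q=\psi_z(b)$, put
$$N^z(p,q)=1+I_z(N(a,b)-1)I_z^*,\qquad J^z(p)=1+I_z(J_a-1)I_z^*,$$
$$m^z(p,f)=M(f\circ\beta_z)+I_zK_a(f)I_z^*.$$
The form of $E_z$ is $(J^z(z)\cdot,\cdot)_{L^2}$, its norms are $\|v\|_a=\|N^z(p,z)v\|_{L^2}$, and $f$ acts by $m^z(z,f)$. Checking separately on $\operatorname{im}I_z$ and on $W_z$ gives the exact identities
$$\begin{gathered}N^z(p,q)N^z(q,q')=N^z(p,q'),\qquad N^z(p,q)^*J^z(p)N^z(p,q)=J^z(q),\\ N^z(p,q)\,m^z(q,f)=m^z(p,f)\,N^z(p,q).\end{gathered}\tag{6.1}$$

### Comparing base points

By Rauch's comparison theorem, $\psi_z^{-1}$ is $1$-Lipschitz. On any fixed ball, the metric pulled back by $\psi_z$ tends uniformly to the hyperbolic metric as $\varepsilon\to0$.

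Let $d(z,z')\le R$. By Arzelà–Ascoli, there is an isometry $g:H_{z'}\to H_z$ whose distance from $\psi_z^{-1}\psi_{z'}$ on $\mathbb B(o,3L)$ tends to $0$ with $\varepsilon$, uniformly in $X,z,z'$. Identify tangent spaces with $\mathbf R^n$ by arbitrary orthonormal frames. Then $g$ lies in a compact subset of $G$ depending only on $R$.

**Lemma 6.2.** *For $z',p,q\in\mathbb B(z,R)$ and $\|f\|_{C^k}\le1$, we have, in operator norm,*
$$N^{z'}(p,q)=N^z(p,q)+o(1),\qquad J^{z'}(p)=J^z(p)+o(1),$$
$$m^{z'}(p,f)=m^z(p,f\circ g^{-1})+o(1).$$

*Proof.* We first show that
$$\sup_X|\beta_z-g\cdot\beta_{z'}|=o(1).\tag{6.2}$$
Everywhere on $X$ we have $|\beta_z-[\psi_z^{-1}]|\le1-\tanh L$. So (6.2) holds on $\mathbb B(z',L)$ by the choice of $g$. For $y$ outside this ball, let $y'\in[z',y]$ be at distance $L$ from $z'$. Then $\beta_{z'}(y)=\beta_{z'}(y')$. By (2.1), the image of $[y',y]$ under $[\psi_z^{-1}]$ has Euclidean length at most $\int_L^\infty dr/\cosh(r-R)=o(1)$. This proves (6.2).

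Next we show that, uniformly for $h$ in any fixed compact subset of $L^2(S)$,
$$\|I_{z'}h-I_z\pi(g)h\|=o(1).\tag{6.3}$$
Both maps are isometries, so it suffices to treat a single continuous $h$, which we extend continuously to $D$. We have
$$I_{z'}h=(h\circ\beta_{z'})\,I_{z'}1,\qquad I_z\pi(g)h=(h\circ g^{-1}\circ\beta_z)\,I_z\pi(g)1.$$
By (6.2), it is enough to treat $h=1$.

Letting $\varepsilon\to0$ with $L$ fixed reduces us to $X=H$, $z=o$ and $z'=go$. Let $(r,\omega)$ be polar coordinates at $o$, and let $r'$ be the distance to $go$. Up to a common constant, the two functions are
$$\mathbf 1_{[L,2L]}(r')\,(\sinh r')^{-(n-1)/2}\qquad\text{and}\qquad\mathbf 1_{[L,2L]}(r)\,\big(B((1,\omega),go)\sinh r\big)^{-(n-1)/2}.$$
Since $\cosh r'=B((1,\omega\tanh r),go)\cosh r$, their ratio is $1+o(1)$ on the region $L+R\le r\le2L-R$. This region carries the fraction $1-2R/L$ of the squared norm of the second function. Both $I_{z'}1$ and $I_z\pi(g)1$ are nonnegative unit vectors, so their scalar product is $1-o(1)$. This proves (6.3).

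By finite-rank approximation, (6.3) gives
$$I_{z'}KI_{z'}^*=I_z\,\pi(g)K\pi(g)^{-1}I_z^*+o(1),$$
uniformly for $K$ in a norm-precompact set of compact operators. Apply this to the operators of Lemma 6.1. Their equivariance and continuity, together with (6.2) and the choice of $g$, give the three formulas. ∎

### The connection

For $d(z,p)\le1$, regard $A=N^z(z,p)$ as an isomorphism $E_p\to E_z$. By (6.1) and Lemma 6.2,
$$A^\dagger A=J^p(p)A^*J^z(z)A=J^p(p)J^z(p)=1+o(1).$$
Hence $\hat A(z,p)=A(A^\dagger A)^{-1/2}$, defined by the binomial series, preserves the forms exactly and equals $A+o(1)$. For $d(p,q)\le1$, let $y$ be the midpoint of $[p,q]$ and put
$$U(p,q)=\hat A(y,p)^{-1}\hat A(y,q).$$
The definition involves no choices, so $U$ is a real $\Gamma$-equivariant connection. By Lemma 6.2, (6.1) and the convexity of balls,
$$U(p,q)=N^z(p,q)+o(1)\qquad\text{for all }p,q\in\mathbb B(z,R).\tag{6.4}$$

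We check that $U$ is $(R,o(1))$-admissible.

* Its defect is $o(1)$, by (6.4) and (6.1).
* Condition (A1) follows from Rauch's theorem.
* For (A2), if $p=\psi_z(b)$, then $\|U(z,p)v\|_b=\|N^z(p,z)U(z,p)v\|_{L^2}=(1+o(1))\|v\|$.
* For (A3), take the isometry $g$ above with $z'=p$. For $\|f\|_{C^k}\le1$,
$$\begin{aligned}U(z,p)\,m^p(p,f)\,U(p,z)&=N^z(z,p)\,m^z(p,f\circ g^{-1})\,N^z(p,z)+o(1)\\&=m^z(z,f\circ g^{-1})+o(1).\end{aligned}$$

To finish, take $t=(t_-+t_+)/2$, and take $R$ at least as large as the radii in Theorem 4.1 and Lemma 4.2. Choose $L$ large and then $\varepsilon$ small. Theorem 4.1 applies to $U$, and the resulting real flat connection $U^\flat$ is $(R,1)$-admissible. Lemma 4.2 gives the representation and the map $\Phi$. ∎
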